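\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.05in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm,enumitem,framed}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ot}{\widetilde O}
\DeclareMathOperator{\far}{far}
\DeclareMathOperator{\sep}{sep}
\newcounter{algorithm}
\newcommand{\algcaption}[1]{\small\setlength{\parindent}{0pt}\refstepcounter{algorithm}\textbf{Algorithm \thealgorithm: #1}\par\smallskip}
\setlist{topsep=3pt,itemsep=2pt,parsep=0pt}

\title{Parallel Minimum Cut in Logarithmic Time and Near-Linear Work}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute an exact minimum cut of a weighted undirected graph with $n$ vertices and $m$ edges in $O(\log n)$ time on an ARBITRARY CRCW PRAM. The algorithm uses $(m+n)\log^{O(1)}n$ processors and is correct with high probability. The best previous time bound with near-linear work was $O(\log^3 n)$.

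In low-space MPC, the algorithm takes $O(\log n)$ rounds with near-linear total memory, which is optimal under the one-cycle versus two-cycles conjecture. Previously, the best bound even for a $(2+\epsilon)$-approximation was $O(\log n\log\log n)$ rounds.

The main step replaces greedy tree packing. In a way that resembles the witnessed spanning-forest construction of Liu, Liu, and Yang, we contract the graph once and recover from the contraction records a small family of spanning trees, one of which crosses the minimum cut at most twice.
\end{abstract}

\tableofcontents

\section{Introduction}

Finding a minimum cut is one of the basic tasks in parallel graph algorithms. It contains connectivity, which only asks whether the minimum cut is zero. A connectivity algorithm may contract any edge it sees, whereas one wrong contraction destroys a minimum cut. The difficulty is to contract at the speed of connectivity and still retain enough information to find the cut.

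Let $G$ be a weighted undirected graph with $n$ vertices and $m$ edges. A cut \emph{$2$-respects} a spanning tree if it contains at most two tree edges. Karger~\cite{Kar00} obtained a near-linear sequential algorithm by packing spanning trees, one of which is $2$-respected by a minimum cut, and then searching each tree. Gawrychowski, Mozes, and Weimann~\cite{GMW20} reduced its time to $O(m\log^2 n)$.

On the PRAM, connectivity takes $O(\log n)$ time~\cite{SV82}. Karger and Stein~\cite{KS96} compute a minimum cut in polylogarithmic time with about $n^2$ processors. Geissmann and Gianinazzi~\cite{GG18} gave the first parallel algorithm with near-linear work and polylogarithmic time. Anderson and Blelloch~\cite{AB21} and L\'opez-Mart\'inez, Mukhopadhyay, and Nanongkai~\cite{LMN21} subsequently lowered the work. All three algorithms take $O(\log^3 n)$ time. They share Karger's packing step, which computes $O(\log^2 n)$ minimum spanning trees one after another.

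In the massively parallel computation (MPC) model, Ghaffari and Nowicki~\cite{GN20} find an exact minimum cut in $O(1)$ rounds when each machine has memory near-linear in $n$. With $n^\delta$ memory per machine and near-linear total memory, they obtain a $(2+\epsilon)$-approximation in $O(\log n\log\log n)$ rounds. Hajiaghayi et al.~\cite{HKOS22} reach the same approximation in $O(\log\log n)$ rounds of the stronger adaptive model. For exact cuts in low-space MPC, simulating the PRAM algorithms gives $O(\log^3 n)$ rounds, against a conditional lower bound of $\Omega(\log n)$.

These results leave open whether minimum cut can be solved in $O(\log n)$ time, like connectivity, with near-linear resources. We show that it can, in both models.

\subsection{LLY Review}

Liu, Liu, and Yang (LLY)~\cite{LLY26} compute a spanning forest in $O(\log d+\log\log n)$ time, where $d$ bounds the component diameters. Their forward pass is the connectivity schedule of Behnezhad et al.~\cite{BDELM19} and Liu, Tarjan, and Zhong~\cite{LTZ20}. It shortens paths by adding virtual edges and by moving edges to vertices of higher level.

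The contribution of LLY is to separate this fast process from the choice of tree edges. Every virtual edge carries an immutable witness, a small record that explains it in terms of older edges. Original edges are selected only in a final recovery pass, which uses ranks to avoid cycles. Earlier algorithms selected original edges in every phase and paid for doing so each time. LLY pay once. They apply their forest to bridges and biconnected blocks.

\subsection{Main Contribution}

Our main contribution is a construction of $2$-respecting trees from a single witnessed contraction.

Throughout, $m=n^{O(1)}$, edge weights are positive integers bounded by $n^{O(1)}$, and $n$ exceeds a suitable constant. We write $\Ot(f)$ for $f\log^{O(1)}n$. An event holds \emph{with high probability} if its failure probability is at most $n^{-\eta}$ for a prescribed constant $\eta$. The letter $c$ denotes a sufficiently large constant depending on $\eta$.

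We use the ARBITRARY CRCW PRAM with $O(\log n)$-bit words. When several processors write to one cell, any one of them may succeed. A processor can draw a random word in one step. Every processor bound below also bounds the shared memory.

\begin{theorem}[Minimum cut]\label{thm:main}
A minimum cut of $G$ can be found with high probability in $O(\log n)$ time on an ARBITRARY CRCW PRAM with $\Ot(m+n)$ processors.
\end{theorem}

\begin{theorem}[Low-space MPC]\label{thm:mpc}
For every fixed $0<\delta<1$, a minimum cut of $G$ can be found with high probability in $O(\log n)$ MPC rounds, with $O(n^\delta)$ memory per machine and $\Ot(m+n)$ total memory.
\end{theorem}

Both theorems rest on the following statement. Put $\xi=10^{-4}$.

\begin{theorem}[Respecting trees]\label{thm:trees}
Let $H$ be an unweighted $\lambda$-edge-connected multigraph with $n$ vertices and $m$ edges, where $100\le\lambda=O(\log n)$ is a given integer. In $O(\log n)$ time with $\Ot(m)$ processors, one can compute $\log^{O(1)}n$ spanning trees such that, with high probability, every cut with at most $(1+\xi)\lambda$ edges $2$-respects one of them.
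\end{theorem}

\begin{table}[htbp]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|c|l|c|}
\hline
\textbf{Problem}&\textbf{Model}&\textbf{Previous}&\textbf{This paper}\\\hline
Exact minimum cut&PRAM&$O(\log^3 n)$~\cite{GG18,AB21,LMN21}&$O(\log n)$\\\hline
Exact minimum cut&MPC&$O(\log^3 n)$, by simulation&$O(\log n)$\\\hline
$(2+\epsilon)$-approximation&MPC&$O(\log n\log\log n)$~\cite{GN20}&$O(\log n)$, exact\\\hline
Finding $2$-respecting trees&PRAM&$O(\log^3 n)$~\cite{Kar00}&$O(\log n)$\\\hline
\end{tabular}
\caption{Time bounds with $\Ot(m+n)$ work or total memory. MPC means low-space MPC.}
\end{table}

The improvement concerns time only. Our polylogarithmic overhead has an exponent of about $2\cdot10^4$, which we have not tried to reduce, while the algorithm of~\cite{AB21} uses $O(m\log^2 n)$ work.

Standard reductions show how much room remains. The MPC round bound is conditionally tight, and the PRAM time is within a factor $O(\log\log n)$ of optimal.

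\begin{theorem}[Lower bounds]\label{thm:lower}
Even on graphs of diameter two, computing the minimum cut weight with probability at least $2/3$ requires
\begin{enumerate}[label=(\roman*)]
\item $\Omega(\log n/\log\log n)$ time on a CRCW PRAM with polynomially many processors;
\item $\Omega(\log n)$ low-space MPC rounds, under the one-cycle versus two-cycles conjecture.
\end{enumerate}
\end{theorem}

\subsection{Technique Overview}

The construction has three ingredients: deferred selection of tree edges, two kinds of witnesses, and a fast test for short walks.

\paragraph{Paying for the sample once.}
Sample each edge of $H$ with probability about $L/\lambda$, where $L=\Theta(\log\log n)$. Contracting the sample reduces the vertex count by a polylogarithmic factor, and the sample misses a fixed minimum cut with probability about $e^{-L}$. Repeating this over $\log n/\log\log n$ phases preserves the cut with only polynomially small probability, as in random contraction~\cite{KS96}.

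Like LLY, we choose no tree edges during the forward pass. We contract an edge when nearly all test samples contain a witness walk between its ends. Recovery then draws one fresh sample for all phases together. It uses a recorded edge only where this sample fails to supply a witness. The factor $e^{-L}$ is therefore paid once.

\paragraph{Sample witnesses and bundle witnesses.}
To limit the tree to two crossings, we require the failure probability of a sample witness to be slightly below $e^{-L/2}$. A long cycle whose edges have multiplicity $\lambda/2$ has no edge that passes this test. We therefore also contract \emph{bundles} of $0.35\lambda$ parallel edges. Together, the two rules collapse every small set whose boundary is nearly minimum. This makes sampled components merge faster than they do on a cycle, which is enough for the stricter test to make progress.

\paragraph{Truncated witnessed expansion.}
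A phase has only $O(\log\log n)$ time, so it cannot compute the components of a sample. We show that witness walks of polylogarithmic length suffice. Witnessed expansion detects such walks in $O(\log\log n)$ rounds, whatever the diameter of the sample.

\medskip
Several ingredients have earlier counterparts. Farhadi, Liu, and Shi~\cite{FLS24} also truncate the expansion schedule. Voting among independent contractions appears in~\cite{GNT20}, and heavy-edge contraction in~\cite{PR90}. Gupta et al.~\cite{GHLL22} use a scarcity of small cuts to speed up random contraction for the $k$-cut problem. In the sequential directed setting, Fleischmann et al.~\cite{FLSW26} recently avoided packing by a different method, with $O(\log n)$ successive rounds of arborescence sampling. Our short-walk test is a variant of the expansion that LLY use, and our deferred recovery resembles theirs. We do not need their depth bound, and creation times take the place of their ranks.

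\section{Contraction by witnessed expansion}\label{sec:forward}

This section describes the forward pass. We first give the short-walk test, then the contraction schedule, and finally a bound on the number of phases.

\subsection{Virtual edges and the short-walk test}

Put $z=\lceil\log_2 n\rceil$. The test receives a graph on at most $n$ vertices, a length $\ell\le n$, and a list of vertex pairs. It is a variant of the schedule of~\cite{BDELM19,LTZ20,LLY26}. Since we allow polylogarithmic overhead, its storage can be laid out in advance.

\paragraph{Dictionaries.}
A \emph{dictionary of capacity $b$} consists of $\lceil cz\rceil$ tables of $\Theta(b)$ cells. Each table has an independent hash function with collision probability at most $1/(2b)$~\cite{DHKP97}. A key is inserted by writing it to its cell in every table. If there are at most $b$ distinct keys, a given key collides in a given table with probability at most $1/2$. Hence, with high probability, every key is stored somewhere, however write conflicts are resolved. An overfull dictionary stores a subset of its keys. Insertions and lookups take constant time with $O(\log n)$ processors each.

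\paragraph{Levels and slots.}
Let $a_0=0$ and $a_{i+1}=\min\{z,\lfloor3a_i/2\rfloor+1\}$. Let $h=O(\log\log n)$ be the first index with $a_h=z$. Set
\[
R=\lceil12\ln(2^h\ell)\rceil,\qquad n_i=2^{z-a_i},\qquad
b_i=\Bigl\lceil cR\,\frac{n_i}{n_{i+1}}\ln n\Bigr\rceil\ \ (i<h),\qquad b_h=R.
\]
Level $i$ has $Rn_i$ slots, each empty or holding a \emph{node}. For $i\ge1$, we reserve $n_i$ of them for each round. Every node has a \emph{home} vertex. Initially the nodes are the input vertices, at level zero, and each is its own home.

\begin{framed}
\algcaption{Short-Walk Test}\label{alg:test}
\textbf{Input:} A graph, a length $\ell$, and query pairs.\par
\textbf{Output:} \textsc{Yes} or \textsc{No} for each query.
\begin{enumerate}[label=\arabic*.]
\item Repeat $R$ times.
\begin{enumerate}[label=\alph*.]
\item For every $i<h$, each level-$(i+1)$ slot reserved for this round reads a uniformly random level-$i$ slot. If it finds a node from before this round, it becomes a \emph{copy} of that node, with the same home.
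\item For each older node $x$, let $\phi(x)$ be a neighbor of higher level if there is one. Otherwise let $\phi(x)$ be a new copy of a neighbor of equal level, if there is one. Otherwise let $\phi(x)=x$.
\item Each older node of level $i$ inserts its level-$i$ neighbors into a fresh dictionary of capacity $b_i$. It joins every two distinct stored nodes by a new edge.
\item Replace each edge and each query pair $\{x,y\}$ by $\{\phi(x),\phi(y)\}$. Discard edges that become loops.
\end{enumerate}
\item Store all edges in one dictionary. Answer \textsc{Yes} to a query if its two nodes are equal or form a stored edge, and \textsc{No} otherwise.
\end{enumerate}
\end{framed}

\begin{lemma}[Short-walk test]\label{lem:test}
With $M$ edges and queries in total, Algorithm~\ref{alg:test} takes $O(\log\ell+\log\log n)$ time with $\Ot(M+n)$ processors. It answers \textsc{Yes} only for connected pairs. With high probability, it answers \textsc{Yes} for all queried pairs at distance at most $\ell$.
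\end{lemma}
\begin{proof}
Give Step~1c one processor and one edge slot for each pair of cells in a dictionary. At level $i<h$, one round needs $Rn_i\cdot O(b_i^2z^2)$ of them. This is $\Ot(n)$, because $n_i^3/n_{i+1}^2\le2^{z+2}$. Level $h$ needs $\Ot(1)$. Step~1b uses arbitrary writes by the edge processors. Each round therefore takes constant time within the stated resources.

Every edge has a witness walk between the homes of its ends. Indeed, $x$ reaches $\phi(x)$ through the witness of the edge chosen in Step~1b, Step~1c concatenates two witnesses, and Step~1d concatenates three. The ends of a query also move only along witness walks. A \textsc{Yes} answer thus implies connectivity. We never need to expand these walks.

Suppose a node of level $i<h$ has more than $b_i$ neighbors at its level. The probability that none is copied in this round is at most $\exp(-b_in_{i+1}/(Rn_i))\le n^{-c}$. Level $h$ has at most $b_h$ nodes. Hence, with high probability, in every round each node $y$ with $\phi(y)=y$ stores all its neighbors of equal level. Assume this event.

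Fix a query at distance at most $\ell$ and maintain a walk between its current nodes. Give an edge between levels $i$ and $j$ the weight $2^{-i}+2^{-j}$. The walk initially weighs at most $2\ell$, and applying $\phi$ increases no weight. While the walk has at least two edges, divide it into blocks of two or three consecutive edges. Consider a block whose lowest level is $i$. It weighs at most $6\cdot2^{-i}$. If one of its level-$i$ nodes moves, it loses at least $2^{-i-1}$. Otherwise no such node has a higher neighbor, so the entire block has level $i$ and stays fixed. Step~1c then lets us replace its first two edges by at most one.

In both cases the block loses at least $1/12$ of its weight. A walk with two or more edges weighs at least $4\cdot2^{-h}>2\ell(11/12)^R$. So after $R$ rounds the walk has at most one edge, and Step~2 answers \textsc{Yes} with high probability.
\end{proof}

\subsection{Shared state and the contraction schedule}

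Fix $H$ and $\lambda$ as in Theorem~\ref{thm:trees}. Define
\[
L=\xi^{-1}\ln z,\quad \theta=e^{-(1/2+6\xi)L},\quad s=e^{L/100},\quad
\tau=\lceil0.35\lambda\rceil,\quad \ell=(2z+1)(4e^L+1).
\]
Then $e^{\xi L}=z$, and $e^L$, $1/\theta$, and $s$ are integer powers of $z$.

Give each edge an independent exponential clock of rate $1/\lambda$. The \emph{sample} $\omega_t$ consists of the edges whose clocks have rung by time $t$. It misses any given $x$ edges with probability $e^{-tx/\lambda}$. The algorithm only draws $\omega_L$, by keeping each edge with probability $1-e^{-L/\lambda}$. This number is computed once to $O(\log n)$ bits by power series, in $O(\log n)$ time. Rounding all random choices to this precision changes the distribution of the execution by at most $n^{-c}$, and we ignore it.

The forward pass maintains a partition of the vertices into \emph{classes}, initially singletons. The \emph{quotient} $Q$ has one vertex per class and keeps all edges between distinct classes. Every cut of $Q$ has at least $\lambda$ edges. For a vertex set $X$, let $\deg X$ count the edges leaving $X$. For an edge $e$ of $Q$ and a sample $\omega_L$ of $Q$, put
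\begin{align*}
\sep(e)&=\Pr[\text{the ends of $e$ are disconnected in }\omega_L],\\
\far(e)&=\Pr[\text{the ends of $e$ are at distance more than $\ell$ in }\omega_L].
\end{align*}

\begin{framed}
\algcaption{Witnessed Contraction}\label{alg:forward}
\textbf{Input:} The multigraph $H$ and the integer $\lambda$.\par
\textbf{Output:} At most $n-1$ immutable records.\par
\smallskip
Run $\lceil c\ln n/\ln z\rceil$ phases. A phase consists of a \textsc{Sample} step, a \textsc{Bundle} step, and another \textsc{Sample} step. Number all steps consecutively by $j=1,2,\ldots$, and clear all marks before each step.
\begin{enumerate}[label=\arabic*.]
\item \textsc{Sample}: Draw $k=\lceil c\ln n\rceil/\theta$ independent samples $\omega_L$ of the quotient. Run Algorithm~\ref{alg:test} on each, with all quotient edges as queries. Mark each edge that receives at most $2\theta k$ answers \textsc{No}. Execute \textsc{Merge}.
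\item \textsc{Bundle}: For every two classes joined by at least $\tau$ edges, mark at least one edge between them. Attach to each marked edge a list of exactly $\tau$ edges between the same two classes. Execute \textsc{Merge}.
\item \textsc{Merge}: Repeat $\lceil4\ln s\rceil$ times.
\begin{enumerate}[label=\alph*.]
\item Every class tosses a fair coin.
\item A tails class with a marked edge to a heads class selects one such edge $e$ and joins that class.
\item It saves the \emph{sample record} $(j,e)$ in a \textsc{Sample} step. In a \textsc{Bundle} step it saves a \emph{bundle record}, consisting of $j$ and the list attached to $e$.
\end{enumerate}
\end{enumerate}
\end{framed}

The records of step $j$ form a forest on the classes present at the start of that step. Its trees are the classes at the end of the step. Distinct records contain disjoint sets of edges: within one step they join different pairs of classes, and afterwards their edges are no longer in the quotient.

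Call a class \emph{unfinished} in a step if a marked edge still leaves it at the end of that step.

\begin{lemma}[One step]\label{lem:step}
A step takes $O(\log\log n)$ time with $\Ot(m)$ processors. If it starts with $N$ classes, it leaves at most $N/s$ unfinished classes in expectation. With high probability, its marking is \emph{correct} in the following sense.
\begin{enumerate}[label=(\roman*)]
\item A \textsc{Sample} step marks every edge with $\far(e)\le\theta$ and no edge with $\sep(e)>4\theta$.
\item A \textsc{Bundle} step marks edges as specified in Algorithm~\ref{alg:forward}.
\end{enumerate}
\end{lemma}
\begin{proof}
Each repetition of \textsc{Merge}, including relabeling the vertices, takes constant time. A class with an outgoing marked edge joins another class with probability at least $1/4$. A class without one never changes. The expected number of unfinished classes is thus at most $N(3/4)^{4\ln s}\le N/s$.

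In a \textsc{Sample} step, both $k$ and $\ell$ are polylogarithmic. The tests and the vote count therefore take $O(\log\log n)$ time. By Lemma~\ref{lem:test}, with high probability the number of \textsc{No} answers for $e$ lies between two binomial variables with means $k\sep(e)$ and $k\far(e)$. Since $\theta k\ge c\ln n$, Chernoff bounds give~(i).

A \textsc{Bundle} step runs $\lceil cz\rceil$ independent replicas. Each hashes the unordered pairs of classes to $O(m)$ buckets of $4\tau^2$ cells, with collision probability at most $1/(4m)$. Every edge writes its identifier to a random cell of its bucket. It then counts the stored edges parallel to it, using $O(\tau^2)$ processors and a prefix sum. If it finds $\tau$ of them, it is marked and keeps their list. This takes $O(\log\tau)=O(\log\log n)$ time and never produces a false mark. Now fix two classes and $\tau$ edges between them. With probability at least $1-1/4-1/8$, no other pair uses their bucket and these edges choose distinct cells. Some replica therefore marks the pair with high probability.
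\end{proof}

\subsection{Running time of the forward pass}

We show that a phase reduces the number of classes by a polylogarithmic factor in expectation. The first lemma bounds the edges without short witnesses in terms of the number of sampled components. Its second part combines the sampling argument of Karger, Klein, and Tarjan~\cite{KKT95} with the greedy spanner~\cite{ADDJS93}.

\begin{lemma}[Components and short witnesses]\label{lem:sample}
Let $Q$ be a quotient with at most $N$ vertices, and let $f(t)+1$ be the expected number of components of $\omega_t$ in $Q$. Then
\begin{enumerate}[label=(\roman*)]
\item $f'(t)=-\frac1{2\lambda}\E\sum_X\deg X\le-f(t)/2$, where $X$ ranges over the components of $\omega_t$;
\item $\sum_e\far(e)\le4\lambda\bigl(f(L-1)+Ne^{-L}\bigr)$.
\end{enumerate}
\end{lemma}
\begin{proof}
There are $\frac12\sum_X\deg X$ edges between components. Each rings at rate $1/\lambda$ and then lowers the count by one. If there are two or more components, each has degree at least $\lambda$. This proves~(i).

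For~(ii), write $\omega_L$ as the union of $\omega_{L-1}$ and an independent sample $\omega'$ of duration one. An edge belongs to $\omega'$ with probability $\pi=1-e^{-1/\lambda}\ge1/(2\lambda)$. Fix $\omega_{L-1}$, with $\kappa$ components, and put $r=e^L$. Choose a maximal set of \emph{centers} at pairwise distance more than $2r$ in $\omega_{L-1}$. Assign each vertex to a center within distance $2r$. In a component with several centers, their balls of radius $r$ are disjoint and have more than $r$ vertices each. The number of centers is therefore $\nu\le\kappa+N/r$.

Scan the edges in a fixed order while building a graph $J$ on the centers. Call an edge \emph{long} if, when it is scanned, the centers of its ends are at distance more than $2z$ in $J$. If a long edge belongs to $\omega'$, join these centers in $J$. Every cycle of $J$ has length at least $2z+2$. A subgraph of minimum degree three would thus have more than $2^z\ge n$ vertices. No such subgraph exists, so $J$ has at most $2(\nu-1)$ edges.

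Whether an edge is long is decided before its membership in $\omega'$ is examined. The expected number of long edges is hence at most $2(\nu-1)/\pi\le4\lambda(\nu-1)$. Each edge of $J$ represents a walk of length at most $4r+1$ in $\omega_L$. So the ends of an edge that is not long are within distance $2z(4r+1)+4r\le\ell$. Averaging over $\omega_{L-1}$ completes the proof.
\end{proof}

Part~(i) gives $f(L)\le Ne^{-L/2}$, but we need a bound well below $N\theta$. The first two steps of a phase supply the missing factor. We use two classical theorems to show this.

\begin{theorem}[\cite{KS96}]\label{thm:count}
If a graph on at most $s$ vertices has minimum cut $\mu>0$, then for every integer $j\ge2$ it has at most $s^j$ cuts of size at most $j\mu/2$.
\end{theorem}

\begin{theorem}[\cite{GH61}]\label{thm:gh}
Every connected graph has a weighted tree on its vertex set with the following properties. The weight of a tree edge is the size of the graph cut obtained by deleting that edge from the tree. The edge connectivity between two vertices is the least weight on their tree path.
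\end{theorem}

Fix a phase. Let $Q_0$ be the quotient at its start, and let $Q_1,Q_2,Q_3$ be the quotients after its three steps.

\begin{definition}[Small and thin sets]
A set $X$ of vertices of $Q_2$ is \emph{small} if it comprises at most $s$ vertices of $Q_0$ and includes no class left unfinished by the first or second step. A nonempty small set is \emph{thin} if it is not the whole vertex set and $\deg X\le1.1\lambda$.
\end{definition}

\begin{lemma}[Thin sets collapse]\label{lem:thin}
Suppose that the first two markings of the phase are correct. Then every thin set $X$ has at most eight vertices of $Q_2$, and every cut of $Q_2[X]$ has at least $0.45\lambda$ edges.
\end{lemma}
\begin{proof}
Regard $X$ as a vertex set of $Q_0$ and put $\Gamma=Q_0[X]$. We may assume that $\Gamma$ has at least two vertices. For disjoint sets $A$ and $A'$, the number of edges between them is
\begin{equation}\label{eq:between}
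\tfrac12\bigl(\deg A+\deg A'-\deg(A\cup A')\bigr).
\end{equation}
So the minimum cut $\mu$ of $\Gamma$ is at least $(2\lambda-1.1\lambda)/2=0.45\lambda$. This proves the second claim.

\emph{Well-connected edges are marked.}
Put $t_0=9\ln s=0.09L$. For $j\ge2$, Theorem~\ref{thm:count} allows at most $s^{j+1}$ cuts of $\Gamma$ with size in $[j\mu/2,(j+1)\mu/2)$. Each such cut $D$ has $e^{-t_0|D|/\lambda}\le s^{-2j}$. Summing over all cuts gives $\sum_De^{-t_0|D|/\lambda}\le\sum_{j\ge2}s^{1-j}\le1$. Let $e$ be an edge whose ends are $0.6\lambda$-edge-connected in $\Gamma$. Every path of $\Gamma$ is shorter than $s\le\ell$, so
\[
\far(e)\le\sum_{|D|\ge0.6\lambda}e^{-L|D|/\lambda}\le e^{-0.6(L-t_0)}=e^{-0.546L}\le\theta .
\]
The first step therefore marks $e$.

\emph{The well-connected groups form a path.}
Take the tree of Theorem~\ref{thm:gh} for $\Gamma$ and contract its edges of weight at least $0.6\lambda$. This leaves a tree whose vertices we call \emph{groups}. Two vertices of one group are $0.6\lambda$-edge-connected in $\Gamma$, and each remaining tree edge defines a cut of $\Gamma$ smaller than $0.6\lambda$.

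If there are several groups, a leaf group sends more than $0.4\lambda$ edges out of $X$. Since $\deg X\le1.1\lambda$, there are only two leaves. So in all cases the groups form a path $Y_1,\ldots,Y_q$. Let $\beta_i$ count the edges from $Y_i$ to the outside of $X$. Then
\begin{equation}\label{eq:interior}
\sum_{1<i<q}\beta_i<0.3\lambda .
\end{equation}
An interior group has degree below $1.2\lambda+0.3\lambda$, and an end group has degree below $0.6\lambda+1.1\lambda$. Both bounds are less than $2\lambda$. Each component of $Q_0[Y_i]$ contributes at least $\lambda$ to $\deg Y_i$, so $Q_0[Y_i]$ is connected. All its edges are marked in the first step. As $X$ includes no unfinished class, $Y_i$ lies within one vertex of $Q_1$.

\emph{Consecutive groups are joined by bundles.}
For $2\le i\le q-2$, we have $\deg(Y_i\cup Y_{i+1})<1.2\lambda+\beta_i+\beta_{i+1}$. By~\eqref{eq:between}, at least $0.35\lambda$ edges join $Y_i$ and $Y_{i+1}$, unless $\beta_i+\beta_{i+1}>0.1\lambda$. By~\eqref{eq:interior}, there are at most five such exceptions. In every other case, the two groups already share a class of $Q_1$, or the second step marks an edge between their classes. Since $X$ includes no unfinished class, they share a vertex of $Q_2$. Counting also the first and last pair of groups, the path is broken in at most seven places.
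\end{proof}

\begin{lemma}[Faster decay]\label{lem:decay}
Let $Q_0$ have $N$ vertices, and suppose that the first two markings are correct. Let $B$ be $N/s$ plus the total number of classes left unfinished by these two steps. Then the function $f$ of Lemma~\ref{lem:sample} for $Q_2$ satisfies
\[
f(L-1)=O\bigl(B\,e^{-(1/2-1/110)L}\bigr).
\]
\end{lemma}
\begin{proof}
We first count thin sets. By Lemma~\ref{lem:thin}, the sample $\omega_{13}$ connects a thin set internally with probability at least $1-127e^{-13\cdot0.45}>1/2$. Independently, it misses the boundary with probability at least $e^{-14.3}$. Thus each thin set is a component of $\omega_{13}$ with probability at least $e^{-15}$. There are at most $N$ components, so there are at most $e^{15}N$ thin sets. Each has degree at least $\lambda$. The expected number of thin components of $\omega_t$ is therefore at most $e^{15}Ne^{-t}$.

At most $B$ components fail to be small. If there are several components, every small one that is not thin has degree above $1.1\lambda$. Lemma~\ref{lem:sample}(i) now gives
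\[
f'(t)\le-0.55\bigl(f(t)-B-e^{15}Ne^{-t}\bigr).
\]
Equivalently, the derivative of $e^{0.55t}(f(t)-B)$ is at most $0.55e^{15}Ne^{-0.45t}$. Integrating from $f(0)\le N$ yields $f(t)\le B+O(Ne^{-0.55t})$. At time $t_1=L/55$ we have $e^{-0.55t_1}=1/s$, so $f(t_1)=O(B)$. Apply $f'\le-f/2$ on the remaining interval $[t_1,L-1]$.
\end{proof}

\begin{theorem}[Forward pass]\label{thm:forward}
Algorithm~\ref{alg:forward} takes $O(\log n)$ time with $\Ot(m)$ processors. With high probability, all its markings are correct and it ends with a single class.
\end{theorem}
\begin{proof}
There are $O(\log n/\log\log n)$ steps, so Lemma~\ref{lem:step} gives the resource bounds and the correctness of the markings.

Define $\Phi$ as the number of classes minus one while all markings so far are correct, and as zero otherwise. Condition on the history before a phase with $\Phi=N-1\ge1$. Suppose that the three markings of the phase are correct. By Lemma~\ref{lem:sample}(ii), the third step leaves at most $4\lambda(f(L-1)+Ne^{-L})/\theta$ edges of $Q_2$ unmarked. If the marked edges form several components, at least $\lambda$ unmarked edges leave each of them. The number of these components is therefore at most
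\[
1+8\bigl(f(L-1)+Ne^{-L}\bigr)/\theta .
\]
Every vertex of $Q_3$ is either such a component or an unfinished class.

Lemma~\ref{lem:step} gives $\E B\le3N/s=3Ne^{-L/100}$. Note that $1/100-1/110>9\xi$. By Lemma~\ref{lem:decay}, the expectation of $\Phi$ after the phase is at most
\[
O\bigl(Ne^{-(1/2+9\xi)L}/\theta\bigr)+N/s=O(Nz^{-3})\le(N-1)/z .
\]
After $\lceil c\ln n/\ln z\rceil$ phases, $\E\Phi\le n^{1-c}$. Markov's inequality finishes the proof.
\end{proof}

\section{Respecting Trees without Tree Packing}\label{sec:recover}

In this section, we turn the records into spanning trees of $H$. Fix a forward pass whose markings are correct and which ends with one class. Recovery uses fresh randomness.

\begin{framed}
\algcaption{Tree Recovery}\label{alg:recover}
\textbf{Input:} $H$ and the records of Algorithm~\ref{alg:forward}.\par
\textbf{Output:} A spanning tree of $H$.
\begin{enumerate}[label=\arabic*.]
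\item Draw one sample $\omega=\omega_L$ of $H$. Give its edges weight zero.
\item The \emph{representative} of a sample record is its edge. For each bundle record, choose a representative independently and uniformly from its list. A representative from step $j$ receives weight $j$, unless it lies in $\omega$.
\item Return the minimum spanning forest of $\omega$ and the representatives, breaking ties by edge identifier.
\end{enumerate}
\end{framed}

For every choice of representatives, those from steps before $j$ have as their components the classes at the start of step $j$. This follows by induction on $j$, since all edges of a list join the same two classes. In particular, the output is a spanning tree. A minimum spanning forest can be computed deterministically in $O(\log n)$ time with linearly many processors~\cite{CHL01}, so Algorithm~\ref{alg:recover} has the same bounds.

\subsection{Favorable samples}

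Fix a cut of $H$ whose edge set $C$ has $|C|\le(1+\xi)\lambda$, and put $\sigma=(1/2+3\xi)\lambda$. Since $\lambda\ge100$,
\begin{equation}\label{eq:constants}
\tau\le\sigma<3\tau/2,\qquad |C|<2\sigma,\qquad |C|\le3(\tau-1).
\end{equation}
For a sample record $(j,e)$ with $e\in C$, define a multigraph $K_e$ with edge set $C$. Its vertices are obtained by contracting the classes at the start of step $j$ and the edges of $\omega\setminus C$. Call the record \emph{weak} if the ends of $e$ are distinct in $K_e$ and can be separated there by deleting fewer than $\sigma$ edges.

\begin{definition}[Favorable execution]
An execution of Algorithm~\ref{alg:recover} is \emph{favorable} for $C$ if
\begin{enumerate}[label=(\roman*)]
\item $\omega\cap C=\emptyset$;
\item no sample record with its edge in $C$ is weak;
\item every bundle record whose representative lies in $C$ has its entire list in $C$.
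\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:favorable}
An execution is favorable for $C$ with probability at least $e^{-2L}/(2\tau^3)$.
\end{lemma}
\begin{proof}
The three conditions depend on $\omega\cap C$, on $\omega\setminus C$, and on the representatives, respectively. They are therefore independent. Condition~(i) has probability $e^{-L|C|/\lambda}\ge e^{-2L}$.

Consider a sample record $(j,e)$ with $e\in C$, and condition on a value of $\omega\setminus C$ that makes it weak. With probability at least $e^{-L\sigma/\lambda}$, the sample misses the separating edges. The ends of $e$ are then disconnected by $\omega$ in the quotient at the start of step $j$. Since $e$ was marked in that step,
\[
\Pr[(j,e)\text{ is weak}]\le\sep(e)\,e^{L\sigma/\lambda}\le4\theta\,e^{(1/2+3\xi)L}=4z^{-3}.
\]
There are at most $|C|=O(z)$ such records, so~(ii) holds with probability at least $1/2$.

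Let $x_1,x_2,\ldots$ count the edges of $C$ in the lists that are not contained in $C$. Each $x_i$ is at most $\tau-1$. The lists are disjoint, so $\sum_ix_i\le3(\tau-1)$ by~\eqref{eq:constants}. Concavity of the logarithm gives $1-x/\tau\ge\tau^{-x/(\tau-1)}$ for $0\le x\le\tau-1$. Thus~(iii) has probability $\prod_i(1-x_i/\tau)\ge\tau^{-3}$.
\end{proof}

\subsection{Counting the crossing edges}

\begin{lemma}[At most two crossings]\label{lem:two}
In a favorable execution, the output tree contains at most two edges of $C$.
\end{lemma}
\begin{proof}
For the analysis, build the tree by Kruskal's algorithm. At any moment, let $K$ be the multigraph with edge set $C$ on the current components, with loops retained. Suppose that an edge $e\in C$ is about to be accepted and joins components $p$ and $q$. By condition~(i), it is the representative of a record.

If this is a bundle record, condition~(iii) gives $\tau$ edges of $K$ between $p$ and $q$. If it is a sample record, then $\omega$ and all representatives from earlier steps have already been scanned. So $K$ arises from $K_e$ by identifying vertices. Condition~(ii) and Menger's theorem then give at least $\sigma$ edge-disjoint paths from $p$ to $q$ in $K$. In both cases, $K$ has at least $\tau$ nonloop edges.

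Assume that $e_1,e_2,e_3$ are the first three accepted edges of $C$. Let $K_2$ be the graph $K$ just before $e_2$ is accepted, and let $p_2,q_2$ be the ends of $e_2$ in it. Let $x$ count the edges of $K_2$ between $p_2$ and $q_2$, and let $y$ count its other nonloop edges. Every edge that is still a nonloop just before $e_3$ is counted by $y$. Hence $y\ge\tau$. We also have
\begin{equation}\label{eq:xy}
x+y/2\ge\sigma .
\end{equation}
Indeed, if $e_2$ comes from a bundle record, the left side is at least $3\tau/2$. Otherwise there are at least $\sigma$ edge-disjoint paths from $p_2$ to $q_2$, and each is a direct edge or uses at least two of the other edges.

Suppose first that $e_1$ comes from a bundle record. Its $\tau$ listed edges are loops of $K_2$. Then $|C|\ge\tau+x+y\ge\sigma+3\tau/2>2\sigma$, contrary to~\eqref{eq:constants}.

Suppose instead that $e_1$ comes from a sample record. Before $e_1$ is accepted, every component lies on one side of the cut. So $K$ is bipartite at that moment, with the ends of $e_1$ on opposite sides. The edge-disjoint paths between these ends therefore have odd length. In $K_2$ they form at least $\sigma$ edge-disjoint closed walks of odd length. A closed walk crosses any bipartition an even number of times, so each of these walks has an edge that does not cross. Thus every cut of $K_2$ has at most $|C|-\sigma$ edges.

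Now put $p_2$ and $q_2$ on opposite sides, and place all other vertices of $K_2$ independently at random. The expected size of this cut is $x+y/2$. By~\eqref{eq:xy}, $|C|-\sigma\ge\sigma$, again contrary to~\eqref{eq:constants}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trees}]
Run Algorithm~\ref{alg:forward} once. Then run $\lceil2c\tau^3e^{2L}\ln n\rceil=\log^{O(1)}n$ independent copies of Algorithm~\ref{alg:recover} in parallel, and discard any output that is not a spanning tree. By Theorem~\ref{thm:forward}, this takes $O(\log n)$ time with $\Ot(m)$ processors, and the forward pass succeeds with high probability. Given its success, Lemmas~\ref{lem:favorable} and~\ref{lem:two} show that a fixed cut with at most $(1+\xi)\lambda$ edges $2$-respects some output, except with probability $n^{-c}$. Theorem~\ref{thm:count} bounds the number of such cuts by $n^3$. A union bound completes the proof.
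\end{proof}

\section{Minimum Cut from Respecting Trees}

In this section, we search each tree in $O(\log n)$ time and then handle edge weights. We may assume that $G$ is connected, since otherwise a connectivity algorithm~\cite{SV82} returns a cut of weight zero.

\subsection{The lightest 2-respecting cut}

We combine the interval representation of Bhardwaj, Molina Lovett, and Sandlund~\cite{BLS20} with the batched minimum-prefix structure of Geissmann and Gianinazzi~\cite{GG18}. All sorting is done in advance, so that each level of the structure takes constant time.

Root the spanning tree $T$ and number its vertices $0,\ldots,n-1$ in preorder, visiting a child with the largest subtree first. A tree edge takes the number of its lower end, and $0$ stands for no edge. For an edge $e$ of $G$, let $P_e$ be the set of numbers on the tree path between its ends. This path meets $O(\log n)$ heavy paths, so $P_e$ is a disjoint union of $O(\log n)$ intervals.

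For $i\ne j$, let $S_{ij}$ be the set of vertices whose root path contains exactly one of $i$ and $j$. These sets define exactly the cuts that $2$-respect $T$. An edge $e$ leaves $S_{ij}$ when exactly one of $i,j$ lies in $P_e$. The weight of the cut is therefore
\begin{equation}\label{eq:matrix}
A(i,j)=\sum_ew(e)\bigl([i\in P_e]+[j\in P_e]-2[i\in P_e][j\in P_e]\bigr).
\end{equation}

\begin{framed}
\algcaption{Lightest 2-Respecting Cut}\label{alg:respect}
\textbf{Input:} A weighted graph $G$ and a spanning tree $T$.\par
\textbf{Output:} A lightest cut that $2$-respects $T$.
\begin{enumerate}[label=\arabic*.]
\item Expand~\eqref{eq:matrix} into weighted rectangles of the $n\times n$ grid. Add the weight $1+\sum_ew(e)$ to each diagonal cell.
\item Replace each rectangle $[x,x')\times[y,y')$ of weight $u$ by the points $(x,y),(x',y')$ of weight $u$ and $(x',y),(x,y')$ of weight $-u$. Drop points outside the grid.
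\item Form a balanced binary tree of column intervals. For each interval $I$, sort the rows that contain a point with column in $I$. Link each listed row to the last listed row not exceeding it in each child of $I$.
\item Let $\mathsf{sum}_I(i)$ be the weight of the points $(x,y)$ with $x\le i$ and $y\in I$. At a leaf, compute it by prefix sums and put $\mathsf{low}_I=\mathsf{sum}_I$. Going up, for an interval $I$ with left child $I_1$ and right child $I_2$, set at every listed row
\[
\mathsf{sum}_I=\mathsf{sum}_{I_1}+\mathsf{sum}_{I_2},\qquad
\mathsf{low}_I=\min\{\mathsf{low}_{I_1},\ \mathsf{sum}_{I_1}+\mathsf{low}_{I_2}\}.
\]
Keep a column attaining each minimum.
\item Choose a row $i$ minimizing $\mathsf{low}$ at the root, with its column $j$. Return $S_{ij}$.
\end{enumerate}
\end{framed}

\begin{lemma}\label{lem:respect}
Algorithm~\ref{alg:respect} is correct and takes $O(\log n)$ time with $\Ot(m)$ processors.
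\end{lemma}
\begin{proof}
After Step~2, the value of cell $(i,j)$ is the total weight of the points $(x,y)$ with $x\le i$ and $y\le j$. By induction, $\mathsf{low}_I(i)$ is the minimum over $j\in I$ of the same total restricted to $y\in I$. At the root it is the minimum of row $i$. The values for $I$ change only at its listed rows, and are zero before the first one. So the links of Step~3 supply all child values. The diagonal weights exclude $i=j$ and ensure that the root lists every row. This proves correctness.

Rooting, subtree sizes, and the preorder take $O(\log n)$ time by Euler tours~\cite{TV85} and sorting~\cite{Col88}. Pointer jumping gives depths and the top vertex of each heavy path. One processor then lists the intervals of $P_e$ in $O(\log n)$ time. There are $O(m\log^2 n)$ points, each belonging to $O(\log n)$ column intervals. All sorts, binary searches, and leaf prefix sums run simultaneously for the different intervals, in $O(\log n)$ time. Each of the $O(\log n)$ higher levels in Step~4 takes constant time. Finally, membership in $S_{ij}$ is read from preorder numbers and subtree sizes.
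\end{proof}

\subsection{Weighted graphs}

The reduction to logarithmic connectivity is Karger's skeleton construction. We try all possible scales in parallel.

\begin{theorem}[\cite{Kar99}]\label{thm:skeleton}
Keep the edges of an $n$-vertex multigraph independently, with arbitrary probabilities. If $0<\epsilon<1$ and every cut has expected size at least $c\epsilon^{-2}\ln n$, then with high probability every cut is within a factor $1\pm\epsilon$ of its expected size.
\end{theorem}

Let $\Lambda$ be the least power of two that is at least $9c\xi^{-2}\ln n$.

\begin{framed}
\algcaption{Minimum Cut}\label{alg:main}
\textbf{Input:} A connected weighted graph $G$.\par
\textbf{Output:} A cut of $G$.
\begin{enumerate}[label=\arabic*.]
\item For every power of two $1\le g\le\sum_ew(e)$, in parallel, form a multigraph $H_g$. For an edge $e$, put $x_e=\Lambda\min\{w(e),2g\}/g$. Include $\lfloor x_e\rfloor$ copies of $e$, and one more with probability $x_e-\lfloor x_e\rfloor$.
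\item For every $g$ and every integer $\lambda\in[\Lambda/2,3\Lambda]$, in parallel, run the algorithm of Theorem~\ref{thm:trees} on $H_g$ and $\lambda$.
\item Run Algorithm~\ref{alg:respect} on $G$ and every resulting tree, in parallel. Return the lightest cut found, or an arbitrary cut if there is no tree.
\end{enumerate}
\end{framed}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
There are $O(\log^2 n)$ pairs $(g,\lambda)$, and each $H_g$ has $O(m\log n)$ edges. All loop bounds and array sizes in Sections~\ref{sec:forward} and~\ref{sec:recover} are fixed in advance. The resource bounds thus hold even when $H_g$ is not $\lambda$-edge-connected. Together with Lemma~\ref{lem:respect}, this gives $O(\log n)$ time and $\Ot(m)$ processors.

Let $\lambda^*$ be the minimum cut weight, and consider the scale with $g\le\lambda^*<2g$. Capping the weights at $2g$ changes no minimum cut and leaves every cut with weight at least $\lambda^*$. So the least expected cut size in $H_g$ is $\Lambda\lambda^*/g\in[\Lambda,2\Lambda)$, and the minimum cuts of $G$ attain it. Apply Theorem~\ref{thm:skeleton} with $\epsilon=\xi/3$. With high probability, the edge connectivity $\lambda$ of $H_g$ lies in $[\Lambda/2,3\Lambda]$, and every minimum cut of $G$ has at most
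\[
\frac{1+\xi/3}{1-\xi/3}\,\lambda\le(1+\xi)\lambda
\]
edges in $H_g$. By Theorem~\ref{thm:trees}, with high probability it $2$-respects a tree produced for this pair $(g,\lambda)$. Step~3 then finds a cut of weight $\lambda^*$. All other candidates are also cuts of $G$, so the output is minimum.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mpc}]
One CRCW PRAM step can be simulated in $O(1)$ low-space MPC rounds, with total memory linear in the number of processors and memory cells~\cite{GSZ11}. Apply this simulation to Theorem~\ref{thm:main}.
\end{proof}

\section{Lower Bound}

In this section, we prove Theorem~\ref{thm:lower} by standard reductions. Let $F$ be a graph on $N$ vertices that is either connected or has two components of equal size. Give its edges weight $N$, and join a new vertex to every vertex of $F$ by an edge of weight one. The resulting graph has diameter at most two. A cut lighter than $N$ contains no edge of $F$. The minimum cut weight is therefore $N$ if $F$ is connected, and $N/2$ otherwise.

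\begin{proof}[Proof of Theorem~\ref{thm:lower}]
For~(ii), the conjecture states that low-space MPC with polynomially many machines needs $\Omega(\log N)$ rounds to distinguish an $N$-cycle from two $(N/2)$-cycles with bounded error. Take $F$ to be such an input.

For~(i), we use the two-track parity graph that also appears in~\cite{LLY26}. Given bits $x_1,\ldots,x_k$, create vertices $v_i^b$ for $0\le i\le k$ and $b\in\{0,1\}$. Join $v_{i-1}^b$ to $v_i^{b\oplus x_i}$, and join $v_0^0$ to $v_k^0$. This graph $F$ is built in constant time. It is connected if the parity is odd, and has two equal components otherwise. The minimum cut weight thus determines the parity.

Run $O(k)$ independent copies of the assumed algorithm. By a Chernoff bound and a union bound, their random bits can be fixed so that at least $60\%$ of the copies are correct on each of the $2^k$ inputs. Such a majority is decided by a circuit of constant depth and polynomial size~\cite{AjB84}. Beame and H{\aa}stad~\cite{BH89} proved that parity needs $\Omega(\log k/\log\log k)$ time on a deterministic CRCW PRAM with polynomially many processors, even nonuniformly. The claim follows.
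\end{proof}

\end{document}
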